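# Optimal Monotone Lower Bounds for Approximating Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that approximating the value of an $n\times n$ zero-sum game within $\varepsilon$ by monotone operations takes size $n^{\Theta(\log n/\varepsilon^2)}$. This holds for every $\varepsilon$ between $n^{-c}$ and any constant below $1/2$, where $c>0$ is an absolute constant. The upper bound is the enumeration of small supports due to Althöfer and to Lipton and Young. Our lower bound allows arbitrary nondecreasing real gates with two arguments, and even feedback. In particular, a simultaneous move cannot be replaced by a perfect-information stochastic game of polynomial size, even with error $0.49$. Earlier monotone lower bounds, inherited from perfect matching, require $\varepsilon$ to tend to zero.

## 1 Introduction

Can one simultaneous move be replaced by a sequence of moves made in the open? In a game of perfect information, the value is built from the terminal payoffs by maxima, minima and averages. The value of a matrix game shares a basic feature of these operations: it never decreases when a payoff increases. One might therefore hope to approximate it with a modest number of them. Stochastic games with simultaneous moves [20] could then be turned, one state at a time, into turn-based ones [5].

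Without this restriction the problem is easy. Multiplicative weights finds the value within $\varepsilon$ in $O(\log n/\varepsilon^2)$ rounds [6], and the prox method needs only $O(\log n/\varepsilon)$ [14]. Neither is monotone, since raising one payoff lowers some of the weights. The standard monotone method comes from Althöfer [1] and Lipton and Young [12]. The row player announces a list of $O(\log n/\varepsilon^2)$ rows, the column player replies, and chance picks a row from the list. This takes size $n^{O(\log n/\varepsilon^2)}$. The lists cannot be shortened in general [11], but that says nothing about other monotone methods.

The known obstacles come from circuit complexity. Razborov [18] proved a superpolynomial monotone lower bound for perfect matching, and Cavalar et al. [3] made it exponential. Oliveira and Pudlák [15] used matching to separate monotone linear programs from monotone circuits. Perfect matching can be written as a matrix game, but the gap in its value is inverse polynomial in the size of the graph. These results therefore leave open polynomial size at every constant accuracy. To our knowledge, no superpolynomial bound was known in that regime.

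In this paper we determine the monotone complexity of the problem, up to a constant factor in the exponent, as a function of both $n$ and $\varepsilon$.

**Contributions.** We prove that every monotone approximation has size $n^{\Omega(\log n/\varepsilon^2)}$, so enumerating small supports is optimal. The bound covers the monotone real circuits of [8, 16], and hence the pure dynamic programs of [10]. It also covers systems defined by fixed points, however slowly they converge. It persists for every constant error below the trivial one, $1/2$.

The proof has two parts. The first is a version of Razborov's method of approximations. It builds on the robust sunflowers of Rossman [19], as developed in [4], and on the spread distributions of [2]. Real gates were treated in [7, 8, 16], and Boolean circuits with loops in [13].

The second part is the main new step. We show that the rows beaten by a random sparse column strategy contain a member of any given spread family, except with probability $n^{-\Omega(\log n/\varepsilon^2)}$. Existing sunflower lemmas do not apply, because these rows are far from independent. We reveal the columns one at a time and tilt the spread distribution after each. As in the simulation of Raz and McKenzie [17], a few exceptional coordinates are set aside.

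## 2 Game Model and Monotone Computation

For a payoff matrix $A\in[0,1]^{n\times n}$, the value is
$$\mathrm{val}(A)=\max_x\min_j\,(x^\top A)_j=\min_y\max_i\,(Ay)_i,$$
where $x$ and $y$ are probability vectors. Repeating rows or columns does not change it.

**Definition 1 (Monotone network).** A monotone network of size $s$ has $s$ gates, one of which is the output. Each gate $g$ has two arguments, which are gates or entries of $A$, and a nondecreasing function $f_g:[0,1]^2\to[0,1]$. Cycles are allowed. Updating all gates at once defines an order-preserving map $F_A$ on $[0,1]^s$.

- The network *$\varepsilon$-approximates the value* if, for every $A\in\{0,1\}^{n\times n}$, every fixed point of $F_A$ has output within $\varepsilon$ of $\mathrm{val}(A)$.
- It *separates* two sets of 0/1 matrices, YES and NO, if there is a $\tau$ such that every fixed point has output at least $\tau$ on YES and less than $\tau$ on NO.

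An acyclic network has a unique fixed point and is a monotone real circuit. For such circuits the range $[0,1]$ is no restriction, since on 0/1 inputs each gate takes finitely many values and can be clipped and rescaled.

**Standard tools.** We use Tarski's theorem [21]: an order-preserving map $F$ on a complete lattice has a fixed point. Moreover, it has one below any $z$ with $F(z)\le z$, and one above any $z$ with $F(z)\ge z$.

We also use Hoeffding's inequality [9]: an average of $N$ independent variables in $[0,b]$ exceeds its mean by $x$ with probability at most $e^{-2Nx^2/b^2}$, and likewise for the lower tail.

**Small supports.** The benchmark is the following known bound. Appendix A includes its short proof.

**Proposition 2 ([1, 12]).** *For $0<\varepsilon<1/2$, an acyclic network of size $n^{O(\log n/\varepsilon^2)}$, made of maxima, minima and weighted averages, $\varepsilon$-approximates the value.*

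## 3 Tight Lower Bounds for Monotone Networks

Our hard instances come from a fixed matrix $H=(h_{iy})$ of signs, with $n$ rows and at most $n$ columns. For $V\subseteq[n]$, let $A^V$ have entry $1$ at $(i,y)$ if $i\in V$ and $h_{iy}=1$, and entry $0$ otherwise. We repeat columns to make it square. Thus the only unknown is which rows are available.

A distribution $\mu$ on subsets $P\subseteq[n]$ is *$\kappa$-spread* if $\Pr_{P\sim\mu}[T\subseteq P]\le\kappa^{-|T|}$ for every $T$. The point mass at $\emptyset$ is an example.

**Definition 3 (Hitting property).** A random set $W\subseteq[n]$ is *$(\kappa,R)$-hitting* if, for every $\kappa$-spread distribution $\mu$ on sets of size at most $R$,
$$\Pr[\,W\text{ contains no set in the support of }\mu\,]\le n^{-R}.$$

We first show that this property implies a lower bound, and then exhibit a matrix for which it holds.

### 3.1 From the Hitting Property to Network Size

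**Theorem 4.** *Let $k\ge2$ and $r\ge1$ be integers, and let $\kappa\ge1$ satisfy $\kappa k^4\le n$. Suppose that random sets $I,W\subseteq[n]$ satisfy:*

1. *$\Pr[T\subseteq I]\le(k/n)^{|T|}$ for all $T$, and $A^I\in\mathrm{YES}$ with probability at least $3/4$;*
2. *$W$ is $(\kappa,2r)$-hitting, and always $A^W\in\mathrm{NO}$.*

*Then every monotone network separating YES from NO has size greater than $\frac18(n/\kappa)^{r/2}$.*

*Proof.* Suppose that a network of size $s\le\frac18(n/\kappa)^{r/2}$ separates them with threshold $\tau$.

*Tables.* A table is a function $a$ from subsets of $[n]$ of size at most $r$ to $[0,1]$. For any $V\subseteq[n]$, write
$$a[V]=\max\{a(K):K\subseteq V,\ |K|\le r\}.$$
Give the input entry $(i,y)$ the table $K\mapsto A^K_{iy}$, so that $a[V]=A^V_{iy}$.

Suppose all gates have tables. For a gate $g$ with arguments $u,v$, put $c_g(V)=f_g(a_u[V],a_v[V])$. We want tables satisfying
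$$a_g(K)=\max_\mu\ \min_{P\in\operatorname{supp}\mu}c_g(K\cup P),\tag{1}$$
where $\mu$ ranges over $\kappa$-spread distributions on sets of size at most $2r$. The maximum is attained, since there are finitely many supports. The right side is order-preserving in the tables, so Tarski's theorem provides a solution of (1). Fix one.

*The tables rarely underestimate on $I$.* Call a set $S$ with $|S|\le2r$ *bad* for $g$ if $c_g(S)>a_g[S]$. Let $\mathcal B$ be the family of bad sets of a given size $\rho$, and suppose it is nonempty. Let $\deg(K)$ count its members that contain $K$, and choose $K$ to maximize $\kappa^{|K|}\deg(K)$. By maximality, the uniform distribution on $\{S\setminus K:K\subseteq S\in\mathcal B\}$ is $\kappa$-spread.

If $|K|\le r$, then (1) gives an $S\in\mathcal B$ containing $K$ with $c_g(S)\le a_g(K)\le a_g[S]$, a contradiction. Hence $|K|>r$, and
$$|\mathcal B|\le\kappa^{|K|}\deg(K)\le\kappa^{|K|}n^{\rho-|K|}\le n^\rho(\kappa/n)^r.$$
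So $I$ contains a bad set for some gate with probability at most
$$s\sum_{\rho\le2r}k^\rho(\kappa/n)^r\le2s(\kappa/n)^{r/2}\le\tfrac14.$$

Suppose that $I$ contains no bad set and $A^I\in\mathrm{YES}$. This event has probability at least $1/2$. For each $g$, some $S\subseteq I$ of size at most $2r$ attains both $a_u[I]$ and $a_v[I]$. Therefore
$$c_g(I)=c_g(S)\le a_g[S]\le a_g[I].$$
The vector $z=(a_g[I])_g$ thus satisfies $F_{A^I}(z)\le z$. It lies above a fixed point, so $a_{\rm out}[I]\ge\tau$.

On this event, choose $P\subseteq I$ with $|P|\le r$ and $a_{\rm out}(P)\ge\tau$. Let $\mu_*$ be the conditional law of $P$. It contains a nonempty set $T$ with probability at most $2(k/n)^{|T|}\le\kappa^{-|T|}$, so $\mu_*$ is $\kappa$-spread.

*The tables do not overestimate on some $W$.* Consider $\mu_*$ together with one maximizer in (1) for each pair $(g,K)$. These are at most $2sn^r+1<n^{2r}$ distributions. By the hitting property, some outcome of $W$ contains a set from the support of each.

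For this $W$, take any $g$ and any $K\subseteq W$ with $|K|\le r$. Some $P\subseteq W$ has $a_g(K)\le c_g(K\cup P)\le c_g(W)$. So $z=(a_g[W])_g$ satisfies $z\le F_{A^W}(z)$, and lies below a fixed point. Since $A^W\in\mathrm{NO}$, we get $a_{\rm out}[W]<\tau$. But $W$ contains a set from the support of $\mu_*$, so $a_{\rm out}[W]\ge\tau$, a contradiction. ∎

### 3.2 Random Sign Matrices

Let $n^{-10^{-6}}\le\varepsilon\le10^{-3}$. Throughout, $n$ exceeds an absolute constant, and we make no attempt to optimize constants. Set
$$\theta=64\varepsilon,\qquad \ell=\lceil10^{-4}\theta^{-2}\ln n\rceil,\qquad r=\lfloor10^{-11}\ell\rfloor,$$
$$k=\lceil4\varepsilon^{-2}\ln n\rceil,\qquad \alpha=2\cdot10^{-5},\qquad \kappa=n^{1-\alpha}.$$
Then $2r\le\ell\le k\le n^{\alpha/4}$ and $r=\Theta(\log n/\varepsilon^2)$.

Let $H$ have independent uniform signs. Its columns are divided into $\ell$ *pools* of $\lceil\sqrt n\rceil$ columns each, so there are at most $n$ columns. For a fixed $H$, define two random sets of rows.

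**High value.** Let $I$ be the set of rows obtained in $k$ independent uniform draws. Clearly $\Pr[T\subseteq I]\le(k/n)^{|T|}$.

**Proposition 5.** *With probability $1-o(1)$, the matrix $H$ satisfies $\Pr_I[\mathrm{val}(A^I)\ge\frac12-\varepsilon]\ge3/4$.*

**Low value.** Draw one uniform column $y_t$ from each pool $t$, independently, and let
$$W=\Big\{i:\ \sum_{t=1}^{\ell}h_{iy_t}\le-\theta\ell/8\Big\}.$$
The uniform mixture of $y_1,\dots,y_\ell$ shows that $\mathrm{val}(A^W)\le\frac12-\frac{\theta}{16}=\frac12-4\varepsilon$.

**Proposition 6.** *With probability $1-o(1)$, the matrix $H$ is such that $W$ is $(\kappa,2r)$-hitting.*

The proofs are in Appendices B and C. Fixing an $H$ with both properties and applying Theorem 4 gives the main bound.

**Corollary 7.** *For $n^{-10^{-6}}\le\varepsilon\le10^{-3}$, a monotone network that separates 0/1 matrices of value at least $\frac12-\varepsilon$ from those of value at most $\frac12-4\varepsilon$ has size at least $\frac18n^{\alpha r/2}=n^{\Omega(\log n/\varepsilon^2)}$.*

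An $\varepsilon$-approximation separates these two sets with $\tau=\frac12-2\varepsilon$, so the same bound applies to it.

**Remark.** An acyclic network of depth $d$ uses fewer than $2^d$ gates. The optimal monotone depth in this range is therefore $\Theta(\log^2n/\varepsilon^2)$, with the upper bound given by the construction in Appendix A.

## 4 Robustness to Coarse Errors and Infinite Play

Corollary 7 concerns small errors. A standard amplification extends it to every nontrivial constant error.

**Theorem 8.** *Fix $\gamma>0$. For all sufficiently large $n$ and all $\varepsilon$ with $n^{-10^{-6}}\le\varepsilon\le\frac12-\gamma$, the smallest monotone network that $\varepsilon$-approximates the value has size $n^{\Theta(\log n/\varepsilon^2)}$. The implied constants depend only on $\gamma$.*

*Proof.* By Proposition 2 and Corollary 7, it remains to prove a bound of $n^{\Omega(\log n)}$ for error $\frac12-\gamma$. Put $\varepsilon_0=10^{-3}$, $t=\lceil\varepsilon_0^{-2}\ln(2/\gamma)\rceil$ and $m=\lfloor n^{1/t}\rfloor$.

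Given an $m\times m$ 0/1 matrix $A$, define $A'$ on $t$-tuples of rows and columns. Its entry is $1$ if
$$\frac1t\sum_{p=1}^tA_{i_pj_p}\ge\frac12-\frac52\varepsilon_0,$$
and $0$ otherwise. Pad $A'$ to size $n\times n$ by repetition. All its entries are computed from $A$ by $O(tn^2)$ acyclic monotone gates.

Suppose $\mathrm{val}(A)\ge\frac12-\varepsilon_0$, and let the row player draw $t$ rows independently from an optimal strategy. Against any tuple of columns, Hoeffding's inequality gives a payoff of at least $1-\gamma/2$. Symmetrically, $\mathrm{val}(A)\le\frac12-4\varepsilon_0$ implies $\mathrm{val}(A')\le\gamma/2$.

A network of size $s$ with error $\frac12-\gamma$ therefore separates the two cases, with $\tau=\frac12$. Corollary 7 gives $s+O(tn^2)\ge m^{\Omega(\log m)}$, as required. ∎

We now return to the opening question. A *turn-based gadget* is a finite directed graph whose nonterminal nodes belong to the maximizer, the minimizer or chance. Each terminal pays an entry of $A$ or a constant in $[0,1]$, and infinite play pays $0$. The graph and its probabilities do not depend on $A$. Its size is its number of edges.

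**Corollary 9.** *In the range of Theorem 8, the smallest turn-based gadget whose value is within $\varepsilon$ of $\mathrm{val}(A)$ for all $A$ has size $n^{\Theta(\log n/\varepsilon^2)}$.*

*Proof.* The network of Proposition 2 is such a gadget. For the lower bound, split nodes so that each has at most two successors. The vector of values is then the least fixed point $z^*$ of a continuous network map $F$ made of maxima, minima and averages [5].

For $0<\xi<1$, the map $F_\xi=(1-\xi)F$ is a contraction in the maximum norm. Its unique fixed point $z^\xi$ satisfies $F_\xi^{\,j}(0)\le z^\xi\le z^*$ for every $j$. Letting $\xi\to0$ and then $j\to\infty$ shows that $z^\xi\to z^*$.

There are finitely many 0/1 matrices. So for small $\xi$, the network $F_\xi$ approximates the value within $\varepsilon+\min(\varepsilon,\gamma/2)$. Apply Theorem 8 with $\gamma/2$. ∎

## 5 Discussion

The value of a matrix game can be approximated in polynomial time, yet no monotone method improves on the exponent obtained by listing sparse strategies. Our results concern monotone computation only. They do not exclude reductions that inspect the payoffs in order to choose the graph or its probabilities. Two questions remain.

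**Smaller errors:** For $\varepsilon<n^{-10^{-6}}$ we obtain only $2^{n^{\Omega(1)}}$. Does the monotone size reach $2^{n^{1-o(1)}}$ at $\varepsilon=n^{-1/2}$?

**Semidefinite games:** Do games over density matrices require larger monotone networks than matrix games at constant accuracy, when the input specifies which of a fixed set of constraints are present?

## References

1. I. Althöfer. On sparse approximations to randomized strategies and convex combinations. *Linear Algebra Appl.*, 1994.
2. R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.*, 2021.
3. B. Cavalar, M. Göös, A. Riazanov, A. Sofronova, and D. Sokolov. Monotone circuit complexity of matching. Preprint, 2025.
4. B. Cavalar, M. Kumar, and B. Rossman. Monotone circuit lower bounds from robust sunflowers. *Algorithmica*, 2022.
5. A. Condon. The complexity of stochastic games. *Inform. and Comput.*, 1992.
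6. Y. Freund and R. Schapire. Adaptive game playing using multiplicative weights. *Games Econom. Behav.*, 1999.
7. A. Garg, M. Göös, P. Kamath, and D. Sokolov. Monotone circuit lower bounds from resolution. *Theory Comput.*, 2020.
8. A. Haken and S. Cook. An exponential lower bound for the size of monotone real circuits. *J. Comput. System Sci.*, 1999.
9. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.*, 1963.
10. S. Jukna and H. Seiwert. Approximation limitations of pure dynamic programming. *SIAM J. Comput.*, 2020.
11. P. Klein and N. Young. On the number of iterations for Dantzig–Wolfe optimization and packing-covering approximation algorithms. *SIAM J. Comput.*, 2015.
12. R. Lipton and N. Young. Simple strategies for large zero-sum games with applications to complexity theory. *STOC*, 1994.
13. K. Nakayama and A. Maruoka. Loop circuits and their relation to Razborov's approximation model. *Inform. and Comput.*, 1995.
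14. A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. *SIAM J. Optim.*, 2004.
15. M. de Oliveira Oliveira and P. Pudlák. Representations of monotone Boolean functions by linear programs. *ACM Trans. Comput. Theory*, 2019.
16. P. Pudlák. Lower bounds for resolution and cutting plane proofs and monotone computations. *J. Symbolic Logic*, 1997.
17. R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica*, 1999.
18. A. Razborov. Lower bounds on monotone complexity of the logical permanent. *Math. Notes*, 1985.
19. B. Rossman. The monotone complexity of $k$-clique on random graphs. *SIAM J. Comput.*, 2014.
20. L. Shapley. Stochastic games. *Proc. Natl. Acad. Sci.*, 1953.
21. A. Tarski. A lattice-theoretical fixpoint theorem and its applications. *Pacific J. Math.*, 1955.

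# Supplementary Material

## A Proof of Proposition 2

Draw $q=\lceil\ln(2n)/(2\varepsilon^2)\rceil$ rows independently from an optimal strategy. With probability at least $1/2$, their average is at least $\mathrm{val}(A)-\varepsilon$ in every column. Hence
$$\mathrm{val}(A)-\varepsilon\le\max_{i_1,\dots,i_q}\ \min_j\ \frac1q\sum_{p=1}^qA_{i_pj}\le\mathrm{val}(A).$$
The middle expression takes $O(qn^{q+1})$ gates and depth $O(q\log n)$. ∎

## B Proof of Proposition 5

With probability at least $1-ne^{-\varepsilon^2n/2}$, every column of $A^{[n]}$ has mean at least $\frac12-\frac\varepsilon2$. Fix such an $H$. The average of the $k$ sampled rows falls below $\frac12-\varepsilon$ in some column with probability at most $ne^{-k\varepsilon^2/2}\le1/n$. This average is a mixed strategy supported on $I$. ∎

## C Proof of Proposition 6

Put
$$R=2r,\qquad Q=n^{1/100},\qquad \eta=n^{-1/200},\qquad \Lambda=n^{1/20},\qquad \lambda=\kappa/R.$$
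Besides $R\le\ell\le n^{\alpha/4}$, we use
$$10^{-4}\ln n\le\theta^2\ell\le2\cdot10^{-4}\ln n,\qquad \theta^2R\le10^{-6}\ln n.\tag{2}$$

For a column $y$ and a set $X$ of rows, define a tilt and two truncations of it:
$$\phi_y(X)=\prod_{i\in X}(1-\theta h_{iy}),\qquad \psi_y=\min(\phi_y,Q),\qquad \bar\psi_y=\min(\phi_y,Q^2).$$
For $h=\pm1$ we have
$$\ln(1-\theta h)=-\theta_1h-\theta_2,\tag{3}$$
where $\theta_1=\operatorname{artanh}\theta\in[\theta,1.01\theta]$ and $\theta_2=-\frac12\ln(1-\theta^2)\in[\theta^2/2,\theta^2]$.

### C.1 Properties of the matrix

**Lemma 10.** *With probability $1-o(1)$, the matrix $H$ has the following three properties.*

**(H1)** *For $y$ uniform in any one pool, and all sets $X,X'$ of at most $R$ rows,*
$$\mathbb E_y\,\psi_y(X)\ge1-\eta,\qquad \mathbb E_y\,\bar\psi_y(X)\bar\psi_y(X')\le(1+\theta^2)^{|X\cap X'|}+\eta.$$

**(H2)** *For every set $C$ of at most $\ell$ columns, all but at most $3\ell$ rows satisfy $|\sum_{y\in C}h_{iy}|\le2\sqrt{|C|\ln n}$.*

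**(H3)** *For all $e\le v\le R$, distinct rows $i_1,\dots,i_v$, distinct columns $x_1,\dots,x_e$, and integers $0\le e_1,\dots,e_v\le e$,*
$$\sum_{p\le v}\sum_{q\le e_p}h_{i_px_q}\le4v\sqrt{R\ln n}.$$

*Proof.* For a column of independent signs, $\mathbb E\phi(X)=1$ and $\mathbb E\phi(X)\phi(X')=(1+\theta^2)^{|X\cap X'|}$. Also, by (2),
$$\mathbb E\psi(X)\ge1-\mathbb E\phi(X)^2/Q\ge1-\eta/2.$$
The quantities averaged in (H1) lie in $[0,Q^4]$. So each pool average differs from its mean by more than $\eta/2$ with probability at most $2\exp(-n^{0.41}/2)$. A union bound over at most $2\ell(n+1)^{2R}$ averages proves (H1).

For a fixed $C$, each row violates the inequality in (H2) independently, with probability at most $2n^{-2}$. So $3\ell$ rows do so with probability at most $(2/n)^{3\ell}$. There are at most $(n+1)^\ell$ sets $C$.

Each sum in (H3) has at most $v^2$ independent terms, and exceeds the bound with probability at most $n^{-8R}$. There are at most $n^{4R}$ such sums. ∎

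Fix such an $H$, and a $\kappa$-spread distribution $\mu$ on sets of size at most $R$. We must show that $W$ contains a set in its support, except with probability $n^{-R}$.

### C.2 The tilting process

We reveal $y_1,\dots,y_\ell$ in order, and accept or reject each one. The process maintains:

- a set of *live* rows, initially all rows;
- a nonnegative measure $\nu$ on sets of at most $R$ live rows, initially $\mu$;
- for each row, $\sigma_i=\sum h_{iy}$ and $L_i=\prod(1-\theta h_{iy})$, both over the accepted columns;
- a weight $N(T)>0$ for each set $T$ of at most $R$ live rows, initially $1$.

Write $d(T)=\sum_{P\supseteq T}\nu(P)$, and call $d(\emptyset)$ the *mass*. The *energy* is
$$\mathcal E=\sum_T\lambda^{|T|}\Big(\frac{d(T)}{N(T)}\Big)^2.$$
Here and below, $T$ ranges over sets of at most $R$ live rows. Initially the mass is $1$, and spreadness gives
$$\mathcal E\le\sum_Td(T)(\lambda/\kappa)^{|T|}\le(1+1/R)^R<3.$$

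When a column $y$ is revealed, compute
$$Y_T=\sum_{P\supseteq T}\nu(P)\bar\psi_y(P\setminus T),\qquad Z=\sum_P\nu(P)\psi_y(P),$$
$$D=(Z-d(\emptyset))^2+\sum_T\lambda^{|T|}\Big(\frac{Y_T-d(T)}{N(T)}\Big)^2.$$
If $D>8\sqrt\eta\,\mathcal E$, reject $y$ and change nothing. Otherwise accept it and perform two steps.

1. **Tilt.** Update $\sigma$ and $L$, multiply each $\nu(P)$ by $\psi_y(P)$, and replace all weights by
$$N^{\rm new}(T)=\max_{V\supseteq T}\ \Lambda^{-|V\setminus T|}\,N(V)\,\max\{\phi_y(V),1/Q\},\tag{4}$$
where $V$ ranges over sets of at most $R$ live rows.
2. **Prune.** Every row with $|\sigma_i|>2\sqrt{\ell\ln n}$ ceases to be live. Set $\nu$ to zero on all sets containing such a row.

By (H2), each pruning removes at most $3\ell$ rows. By (2) and (3), a row that survives it has $L_i\le n^{0.03}$. Hence every live row has
$$L_i\le2n^{0.03}\tag{5}$$
at all times, including just after a tilt.

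The weights absorb the fluctuations of $d(T)$ caused by the rows of $T$ itself. The floor $1/Q$ in (4) lets us work with bounded tilts, as (H1) requires. The next lemma shows that neither the floor nor the maximum over $V$ affects the weights of the empty set and of singletons.

**Lemma 11.** *At all times, including just after a tilt:*

(a) *$N(T\cup U)\le\Lambda^{|U|}N(T)$ for disjoint $T,U$ whose union consists of at most $R$ live rows;*

(b) *$N(\emptyset)=1$, and $N(\{i\})=L_i$ for every live row $i$.*

*Proof.* Both claims hold initially. After a tilt, (a) follows by using the maximizer in (4) for $T\cup U$ as a candidate for $T$.

For (b), let $x_1,\dots,x_g$ be the accepted columns, and let $|T|\le1$. Unrolling (4) shows that $N(T)$ is the maximum of
$$\Lambda^{-|V_1\setminus T|}\prod_{q=1}^g\max\{\phi_{x_q}(V_q),1/Q\}\tag{6}$$
over chains $V_1\supseteq\dots\supseteq V_g\supseteq T$. Here $|V_1|\le R$, and the rows of $V_q$ were live when $x_q$ was revealed.

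The constant chain $V_q=T$ gives $L_T:=\prod_{i\in T}L_i$, since $1-\theta>1/Q$. Consider any other chain, and let $v=|V_1|>|T|$.

Each row of $V_1$ belongs to an initial segment of the chain. Its total contribution to $\prod_q\phi_{x_q}(V_q)$ is therefore the value of its $L_i$ at the end of that segment. By (5),
$$\prod_q\phi_{x_q}(V_q)\le L_T\,(2n^{0.03})^{v-|T|}.$$

It remains to bound the effect of the floor. Let $E=\{q:\phi_{x_q}(V_q)<1/Q\}$ and $s_q=\sum_{i\in V_q}h_{ix_q}$. For $q\in E$, (2) and (3) give
$$\theta_1s_q>0.005\ln n,\qquad \ln\frac{1/Q}{\phi_{x_q}(V_q)}\le\theta_1s_q.$$
The columns $x_q$ are distinct and the sets $V_q$ are nested. So for any $E'\subseteq E$ with $|E'|\le v$, (H3) and (2) give
$$\sum_{q\in E'}\theta_1s_q\le4.04\,v\sqrt{\theta^2R\ln n}<0.005\,v\ln n.$$
This forces $|E|<v$. Taking $E'=E$, we see that the floor increases the product by a factor of at most $n^{0.005v}$.

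Since $v\le2(v-|T|)$, the expression (6) is at most $L_T(2n^{0.04}/\Lambda)^{v-|T|}\le L_T$. ∎

**Lemma 12.** *Given any history, the next column is rejected with probability at most $n^{-1/400}$.*

*Proof.* Expand the square and apply (H1), using $\bar\psi_y\ge\psi_y$:
$$\begin{aligned}
\mathbb E_y(Y_T-d(T))^2
&\le\sum_{P,P'\supseteq T}\nu(P)\nu(P')\big((1+\theta^2)^{|(P\cap P')\setminus T|}-1\big)+3\eta\,d(T)^2\\
&=\sum_{U\ne\emptyset,\ U\cap T=\emptyset}\theta^{2|U|}d(T\cup U)^2+3\eta\,d(T)^2.
\end{aligned}\tag{7}$$
The bound (7) for $T=\emptyset$ also holds for $\mathbb E_y(Z-d(\emptyset))^2$, by the same calculation.

Multiply (7) by $\lambda^{|T|}/N(T)^2$ and sum over $T$. For $V=T\cup U$, Lemma 11(a) gives
$$\frac{\lambda^{|T|}}{N(T)^2}\le\frac{\lambda^{|V|}}{N(V)^2}\Big(\frac{\Lambda^2}{\lambda}\Big)^{|U|}.$$
Grouping the terms by $V$, the right sides of (7) therefore sum to at most
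$$\Big((1+\theta^2\Lambda^2/\lambda)^R-1+3\eta\Big)\mathcal E\le4\eta\,\mathcal E.$$
Since $N(\emptyset)=1$, we conclude that $\mathbb E_yD\le8\eta\,\mathcal E$. By Markov's inequality, rejection has probability at most $\sqrt\eta$. ∎

**Lemma 13.** *For every sequence of columns, $\mathcal E\le4$ throughout, and the final mass is at least $1-o(1)$. Moreover, at any time and for any set $K$ of live rows,*
$$\nu\{P:P\cap K\ne\emptyset\}\le2\Big(\lambda^{-1}\sum_{i\in K}L_i^2\Big)^{1/2}.\tag{8}$$

*Proof.* For $T\subseteq P$,
$$\frac{\psi_y(P)}{\max\{\phi_y(T),1/Q\}}\le\min\{\phi_y(P\setminus T),Q^2\}=\bar\psi_y(P\setminus T).$$
Taking $V=T$ in (4), a tilt thus gives $d^{\rm new}(T)/N^{\rm new}(T)\le Y_T/N(T)$. By the triangle inequality and the acceptance rule,
$$\sqrt{\mathcal E^{\rm new}}\le\sqrt{\mathcal E}+\sqrt D\le(1+3\eta^{1/4})\sqrt{\mathcal E}.$$
Pruning cannot increase the energy. As $\ell\eta^{1/4}=o(1)$, the energy stays at most $4$.

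By Lemma 11(b), $\sum_i(d(\{i\})/L_i)^2\le\mathcal E/\lambda$, where the sum is over live rows. The left side of (8) is at most $\sum_{i\in K}d(\{i\})$, so (8) follows from Cauchy–Schwarz.

A tilt changes the mass to $Z$, which loses at most $\sqrt D\le6\eta^{1/4}$. By (5) and (8), a pruning loses at most $4n^{0.03}\sqrt{3\ell/\lambda}$. Over $\ell$ steps, both losses sum to $o(1)$. ∎

### C.3 Completing the proof

Let $\delta=10^{-7}$. By Lemma 12, more than $\delta\ell$ columns are rejected with probability at most
$$2^\ell n^{-\delta\ell/400}\le n^{-\delta\ell/800}\le n^{-R}.$$
Suppose that at most $\delta\ell$ are rejected. We discard two kinds of live rows at the end of the process.

First, discard the rows whose sum over the rejected columns exceeds $\theta\ell/8$. By (2), $2\sqrt{\delta\ell\ln n}\le\theta\ell/8$, so (H2) shows that there are at most $3\ell$ of them. By (5) and (8), the sets containing them have mass $o(1)$.

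Second, discard the rows with $\sigma_i>-\theta\ell/4$. By (3) and (2), each of these has
$$\ln L_i\le\frac{1.01\,\theta^2\ell}{4}-\frac{(1-\delta)\theta^2\ell}{2}\le-\frac{\theta^2\ell}{5}\le-\alpha\ln n.$$
By (8), the sets containing them have mass at most
$$2\sqrt{n^{1-2\alpha}/\lambda}=2\sqrt{Rn^{-\alpha}}=o(1).$$

By Lemma 13, some set $P$ with $\nu(P)>0$ contains no discarded row. This set lies in the support of $\mu$. Each of its rows satisfies
$$\sum_{t=1}^{\ell}h_{iy_t}\le-\frac{\theta\ell}{4}+\frac{\theta\ell}{8}=-\frac{\theta\ell}{8}.$$
Hence $P\subseteq W$, which proves Proposition 6. ∎
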